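\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Permutations sortable by many stacks in series\\ and a problem of Knuth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the early 1970s, Knuth observed that $\lceil\log_2 n\rceil$ stacks in
series can sort every permutation of length $n$, and that about
$\frac12\log_2 n$ stacks are necessary. He asked for the true rate of
growth. Schaeffer raised the constant in the lower bound to $0.561$ in
2012, while the upper bound has only been improved by an additive constant.

We answer Knuth's question by proving that the number of stacks needed is
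$(1+o(1))\log_2 n$. This follows from an enumerative result: the class of
permutations sortable by $k$ stacks in series has growth rate $2^{k+o(k)}$.
The proof represents operation sequences by arch systems, and extracts from
them a much smaller amount of data that still determines the output. If
each stack is replaced by $m$ stacks in parallel, the same results hold
with $m+1$ in place of $2$. For double-ended queues in series, they hold
with $3$ in place of $2$.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A stack can rearrange $n$ items in fewer than $4^n$ ways, which is a
vanishing proportion of all $n!$ orders~\cite[Sec.~2.2.1]{Knuth1}. Suppose
now that its output feeds a second stack, whose output feeds a third, and so
on. A long enough chain can produce every permutation of the $n$ items. How
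long must it be?

Let $k(n)$ be the least number of stacks that suffices. (Logarithms are in
base $2$ unless another base is shown.) Since a stack can merge two sorted
lists, one has $k(n)\le\lceil\log n\rceil$. On the other hand, $k$ stacks
produce at most $4^{kn}$ permutations, so that
$k(n)\ge\frac12\log n-O(1)$. Both bounds appear in the third volume of
\emph{The Art of Computer Programming}, where Knuth poses the determination
of the true rate of growth of $k(n)$ as a research
problem~\cite[Sec.~5.2.4, Exercises~19 and~20]{Knuth3}.

The gap has narrowed only a little since then. The work of
Tarjan~\cite{Tarjan} and Murphy~\cite{Murphy} improves the upper bound by an
additive constant. The lower bound is wasteful because many sequences of
operations produce the same permutation. Albert, Atkinson \&
Linton~\cite{AAL} bounded the number of permutations produced by two stacks
by listing short sequences with identical effect, and counting words that
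avoid the redundant ones. Using relations of this kind,
Schaeffer~\cite{Schaeffer} proved that $k(n)\ge0.561\log n-O(1)$. To our
knowledge this is the best lower bound to date. We refer to~\cite{Vatter}
for a recent collection of open problems that includes sorting machines.

In this paper we solve Knuth's problem, by showing that merging is
asymptotically optimal:
\[
k(n)=\log n-O\big((\log n\,\log\log n)^{2/3}\big).
\]
The lower bound holds for almost all permutations, and for every acyclic
network of stacks.

Redundant sequences also arise in the work of Albert \& Bousquet-M\'elou~\cite{ABM} on
two stacks in parallel. They draw an operation sequence as a system of
coloured arches, identify the features of this picture that have no effect
on the output, and count what remains once these features have been
normalised. For their machine this gives a bijection, and exact functional
equations. We use the same picture for a long chain of stacks, but settle for
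an injection. Roughly speaking, we show that when the arch systems are viewed
at a well chosen scale, only one bit per item and per stack needs to be
kept. It tells whether the item goes through the stack almost at once, or is
stored there for a long time. The argument applies equally to a chain in
which each link consists of $m$ stacks in parallel. In particular,
$(1+o(1))\log_3n$ copies of the machine of~\cite{ABM} are needed to sort $n$
items.

We also borrow three ideas from complexity theory. The first is to record
only the block in which an item lies, and to pay just once for the order
inside blocks. It comes from lower bounds for permuting data in external
memory, due to Floyd~\cite{Floyd} and Aggarwal \& Vitter~\cite{AV}. The second
is that, once time has been cut into windows, a stack links only linearly
many pairs of windows (see for instance Paul, Pippenger, Szemer\'edi \&
Trotter~\cite{PPST}). The third is to set aside the edges in a sparsely
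populated range of scales, in the spirit of Valiant~\cite{Valiant}. Applied to
one stack at a time, block counting loses a constant factor at every stack,
and such a factor is exactly what Knuth's question is about. The main new
ingredient is Proposition~\ref{prop:graphs}, which follows the items through
$L$ consecutive stacks and loses only a factor $O(L)$ in all.

A machine sorts a permutation if and only if it produces its inverse from the
identity. The two formulations thus lead to the same numbers, and we shall
speak of producing permutations.

The paper is organised as follows. In Section~\ref{sec:arches} we describe the
machine and its arch systems, and we group the long arches into a small
number of \emph{bundles}. In Section~\ref{sec:packets} we use these bundles to
control how a block of consecutive items is dispersed by several successive
stacks. The main results are stated and proved in Section~\ref{sec:asympt}.
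Section~\ref{sec:final} extends them to other networks and devices, and lists
a few questions. All proofs are elementary and self-contained.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Operation sequences and arch systems}
\label{sec:arches}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We fix an integer $m\ge1$ and write
\[
q=m+1.
\]
Knuth's problem is the case $m=1$, $q=2$. A \emph{bank} consists of $m$
stacks in parallel. It has $2m$ operations: for $1\le c\le m$, the operation
$I_c$ pushes the next incoming item on stack $c$, and $O_c$ pops stack $c$
and sends the item out. The passage of $n$ items through a bank is described
by a word of length $2n$ on these $2m$ letters, called an \emph{operation
sequence}. We refer to the places $1,\dots,2n$ in this word as \emph{times}.

As in~\cite{ABM}, we represent an item $x$ that is input at time $a(x)$ and
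output at time $b(x)$ by an \emph{arch} joining $a(x)$ to $b(x)$, coloured by
the stack that it uses. Arches of the same colour do not cross. The
\emph{length} of the arch is $b(x)-a(x)$.

Our machine consists of $k$ banks in series: an item that leaves the $j$th
bank enters the $(j+1)$th. A \emph{run} of the machine is a list of $k$
operation sequences of length $2n$, one for each bank. Every such list can be
carried out with no storage between the banks. Indeed, given a schedule for
the first $j$ banks, we identify the outputs of bank $j$ with the inputs of
bank $j+1$, in order, and insert the outputs of bank $j+1$ between them as its
operation sequence prescribes.

The items are called $1,\dots,n$, and enter the machine in this order, which
we call the order at \emph{level} $0$. For $1\le j\le k$, the order at level
$j$ is the one in which they leave the $j$th bank. Each item thus has a
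\emph{position} in $\{1,\dots,n\}$ at each level. The order at level $k$ is the
permutation produced by the run. We say that it is \emph{achievable} with $k$
banks, and denote by $s_{k,n}$ the number of such permutations of length $n$.
Since a bank can leave the order unchanged, $s_{k,n}$ is non-decreasing
in~$k$.

The following lemma is Knuth's merging argument, written for general $m$.

\begin{Lemma}\label{lem:merge}
Every permutation of length at most $q^k$ is achievable with $k$ banks.
\end{Lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Cut the input into $q$
consecutive segments of length at most $q^{k-1}$. The first $k-1$ banks can
treat these segments one after the other, and deliver each in any order we
like. Let them deliver the last segment in the order in which its items occur
in the desired permutation, and each of the first $m$ segments in the reverse
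of that order. The last bank stores the $c$th segment on its stack $c$, for
$1\le c\le m$. From then on, the next item required is either on top of a
stack or the next one to arrive. In the latter case it is pushed on any stack
and popped immediately.
\end{proof}

We shall need to measure how much several sets of items are interleaved.

\begin{Definition}
Let the items be placed at distinct points of the real line. The \emph{span}
of a non-empty set of items is the smallest interval that contains it. The
\emph{thickness} of a family of such sets is the largest number of its members
whose spans have a common point.
\end{Definition}

If some closed intervals have a common point, then the largest of their left
endpoints is one. Hence the thickness of a family only depends on the relative
order of the items that occur in it, and does not change if this order is
reversed. In particular, the thickness at the entrance of a bank can be
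computed either from positions or from input times, and the thickness at its
exit either from positions or from output times. We call these the
\emph{input thickness} and the \emph{output thickness}. Replacing each set by a
subset does not increase the thickness (empty sets are always discarded), and
the thickness of a union of families is at most the sum of their thicknesses.

Now let $M$ be a positive integer, called the \emph{scale}, and put
\[
N=\lceil n/M\rceil .
\]
An item is \emph{long} in a given bank if its arch has length at least $M$.

\begin{Lemma}\label{lem:bundles}
The long items of a bank can be partitioned into at most $4mN$ sets, called
\emph{bundles}, in such a way that
\begin{itemize}
\item the bank either preserves or reverses the order of each bundle;
\item the family of bundles has input thickness and output thickness at
most~$m$.
\end{itemize}
\end{Lemma}

Stacks always reverse their bundles. The other possibility will only occur in
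Section~\ref{sec:devices}.

\begin{proof}
Cut the times $1,\dots,2n$ into at most $2N$ \emph{windows}, each consisting of
at most $M$ consecutive times. A long item is input and output in different
windows. Consider one stack, and ignore all items but the long ones that use
it. Call \emph{lot} the set of those that are input during a given window. A
bundle is a non-empty set formed of all the items of a given lot that are
output during a given window.

At the beginning of a window, the stack contains the remains of some lots.
Each of them is contiguous, and lies in its order of arrival. The items output
during the window form an initial segment of this content, read from the top,
and they leave in the order in which they are read. It follows that each bundle
is reversed. It also follows that the bundles of a lot are consecutive pieces
of it, and that the bundles output during a window leave one after the other.
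As the windows are disjoint, the bundles of this stack have input and output
thickness at most $1$.

Among the bundles output during a window, each one except possibly the last
consists of all that remained of its lot. This happens at most once for each
lot. Hence the number of bundles is at most the number of lots plus the number
of windows, which is at most $4N$. We conclude by taking the union over the $m$
stacks.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blocks and packets}
\label{sec:packets}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we fix a run and a scale $M$. We cut the positions
$1,\dots,n$ into $N$ intervals, called \emph{blocks}, all of size $M$ except
possibly the last, which may be smaller. Let $X_j(x)$ be the block that
contains the position of item $x$ at level $j$. Our aim is to show that, apart
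from some items that we lose on the way, the content of a block is dispersed by
$h$ banks over only $O(hq^h)$ blocks on average.

Fix a starting level $i<k$. For each level $j\ge i$ we construct a family of
disjoint non-empty sets of items, called \emph{$(i,j)$-packets}. The
$(i,i)$-packets are the contents of the $N$ blocks at level $i$. Now let
$j>i$, and let $P$ be an $(i,j-1)$-packet. In the operation sequence of the
$j$th bank, let $\alpha$ and $\beta$ be the first and last times at which an
item of $P$ is input. We divide the items of $P$ into three kinds.
\begin{enumerate}
\item The items that are long in this bank are grouped by bundle. For each
bundle $\Gamma$, the set $P\cap\Gamma$ is an $(i,j)$-packet if it is non-empty.
\item The items that are not long, and are output before time $\beta$, form a
single $(i,j)$-packet (if there are any). We call it the \emph{inner part} of
$P$.
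\item The items that are not long, and are output after time $\beta$, are said
to be \emph{$(i,j)$-lost}. They belong to no $(i,j)$-packet.
\end{enumerate}
The $(i,j)$-packets are all the sets obtained in this way as $P$ varies. Note
that $X_i$ is constant on each of them.

\begin{Lemma}\label{lem:packets}
Let $j=i+h\le k$, with $h\ge0$. The family of $(i,j)$-packets has thickness at
most $q^h$ at level $j$, and it has at most $(4h+1)q^hN$ members.
\end{Lemma}

\begin{proof}
Both statements are clear for $h=0$. Let $h\ge1$, and assume that they hold for
the $(i,j-1)$-packets, which we call the old packets. In the $j$th bank, the
old packets have input thickness at most $q^{h-1}$.

Let $P$ be an old packet, whose input times have span $[\alpha,\beta]$. The
items of its inner part are output during $[\alpha,\beta]$. Hence the inner
parts have output thickness at most $q^{h-1}$. Now fix a bundle $\Gamma$. The
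sets $P\cap\Gamma$, for $P$ an old packet, have input thickness at most
$q^{h-1}$. Since the bank preserves or reverses the order of $\Gamma$, they
also have output thickness at most $q^{h-1}$. By Lemma~\ref{lem:bundles}, a
given point lies in the output spans of at most $m$ bundles. The new packets
therefore have output thickness at most
\[
q^{h-1}+m\,q^{h-1}=q^h .
\]

Let $p$ be the number of old packets. There are at most $p$ inner parts. If
$P\cap\Gamma$ is non-empty, the input spans of $P$ and $\Gamma$ intersect, so
that the left endpoint of one of them lies in the other. The left endpoint of
an old packet lies in the spans of at most $m$ bundles. The left endpoint of a
bundle lies in the spans of at most $q^{h-1}$ old packets. As there are at most
$4mN$ bundles, the number of new packets is at most
\[
p+mp+4mNq^{h-1}\le(4h-3)q^hN+4q^hN=(4h+1)q^hN .\qedhere
\]
\end{proof}

For $i<j\le k$, we define a bipartite graph $G_{i,j}$ between the blocks at
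level $i$ and the blocks at level $j$. Its edges are the distinct pairs
$(X_i(x),X_j(x))$, where $x$ ranges over the items that belong to an
$(i,j-1)$-packet. In other words, $x$ either belongs to an $(i,j)$-packet or
is $(i,j)$-lost.

\begin{Proposition}\label{prop:graphs}
Let $j=i+h\le k$, with $h\ge1$. The graph $G_{i,j}$ has at most $8hq^hN$ edges.
\end{Proposition}

\begin{proof}
Since $X_i$ is constant on an $(i,j)$-packet, this packet contributes at most
one edge for each block that its span meets at level $j$. The number of these
blocks is one more than the number of boundaries between blocks that the span
contains. There are $N-1$ boundaries, and each lies in at most $q^h$ spans. By
Lemma~\ref{lem:packets}, the $(i,j)$-packets thus contribute at most
$(4h+2)q^hN$ edges.

Now consider the items lost from a given $(i,j-1)$-packet. With the above
notation, they are output after time $\beta$ and before time $\beta+M$. Their
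positions at level $j$ thus lie in an interval of fewer than $M$ integers, which
meets at most two blocks. In all, the lost items contribute at most
$2(4h-3)q^{h-1}N\le(4h-3)q^hN$ edges. Adding the two bounds gives the result.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Asymptotic enumeration}
\label{sec:asympt}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

%======================================
\subsection{The main results}
%======================================

The machine can treat two consecutive segments of its input one after the
other, so the sequence $(s_{k,n})_{n\ge1}$ is super-multiplicative. By Fekete's
lemma, the \emph{growth rate}
\[
\gamma_k=\lim_{n\to\infty}s_{k,n}^{1/n}=\sup_{n\ge1}s_{k,n}^{1/n}
\]
exists.

\begin{Theorem}\label{thm:growth}
There is an absolute constant $C$ such that, for all $m\ge1$ and $k\ge2$, the
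growth rate of the permutations achievable with $k$ banks of $m$ stacks
satisfies
\[
\frac{q^k}{e}\le\gamma_k\le q^{\,k+C(k\log k)^{2/3}},
\]
where $q=m+1$. In particular, $\gamma_k^{1/k}\to m+1$ as $k\to\infty$.
\end{Theorem}

The proof occupies the rest of this section. We first derive the answer to
Knuth's question, which is the case $m=1$ of the following statement.

\begin{Corollary}\label{cor:knuth}
Fix $m\ge1$, and let $k_m(n)$ be the least number of banks with which every
permutation of length $n$ is achievable. For $n$ large enough,
\[
\log_{m+1}n-(C+1)(\log n\,\log\log n)^{2/3}<k_m(n)\le\lceil\log_{m+1}n\rceil .
\]
Moreover, if the number of banks does not exceed the left-hand side, then the
proportion of permutations of length $n$ that are achievable is at most
$2^{-n}$.
\end{Corollary}

\begin{proof}
The upper bound is Lemma~\ref{lem:merge}. Put
$\Lambda=(\log n\,\log\log n)^{2/3}$ and
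$k=\lfloor\log_qn-(C+1)\Lambda\rfloor$. For $n$ large we have
$2\le k\le\log n$, and Theorem~\ref{thm:growth} gives
\[
s_{k,n}^{1/n}\le\gamma_k\le q^{k+C\Lambda}\le nq^{-\Lambda}\le\frac{n}{2e}.
\]
Since $n!\ge(n/e)^n$, it follows that $s_{k,n}\le2^{-n}n!$. The same bound then
holds for any smaller number of banks.
\end{proof}

To prove the upper bound of Theorem~\ref{thm:growth}, we associate with each
run a scale, a \emph{skeleton} and a \emph{routing}. The routing determines the
block in which each item ends. We then count these objects in turn.

From now on, $L$ is an integer with $1\le L\le k$, to be chosen at the end, and
\begin{equation}\label{eq:R}
R=4L^3q^L .
\end{equation}
Until the final proof, we assume that $n\ge R^{L+1}$.

%======================================
\subsection{The scale and the routes}
%======================================

A run has $kn$ arches. The $L$ intervals $[R^{s-1},R^s)$, for
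$2\le s\le L+1$, are disjoint. Hence one of them contains the lengths of at
most $kn/L$ arches. We take the least such $s$, and define the \emph{scale of
the run} to be $M=R^s$. The constructions of Sections~\ref{sec:arches}
and~\ref{sec:packets} are henceforth performed at this scale. Observe that
\begin{equation}\label{eq:MN}
R^2\le M\le R^{L+1}\le n\qquad\text{and}\qquad N\le 2n/M .
\end{equation}
An arch is \emph{short} if its length is less than $M/R$, and \emph{medium} if
its length lies in $[M/R,M)$. Thus there are at most $kn/L$ medium arches.

The \emph{skeleton} of the run is the list of the graphs $G_{i,j}$, for
$0\le i<j\le\min(i+L,k)$. We view it as a single directed graph, whose vertices
are the pairs $(i,A)$ formed of a level and a block. An edge $(A,B)$ of
$G_{i,j}$ goes from $(i,A)$ to $(j,B)$, and we say that it has \emph{height}
$j-i$.

With each item $x$ we associate a path in the skeleton, called its
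\emph{route}. It starts at $(0,X_0(x))$. Suppose that it has reached
$(i,X_i(x))$, with $i<k$. If $x$ is $(i,j)$-lost for some
$j\le\min(i+L,k)$, we take this $j$, which is unique. Otherwise we take
$j=\min(i+L,k)$. In both cases $x$ belongs to an $(i,j-1)$-packet, so the
skeleton has an edge from $(i,X_i(x))$ to $(j,X_j(x))$. This edge is the next
\emph{step} of the route. We continue until level $k$ is reached. The
\emph{routing} of the run is the list of the routes of the items $1,\dots,n$.

\begin{Lemma}\label{lem:steps}
The $n$ routes of a run have at most $4kn/L$ steps in total.
\end{Lemma}

\begin{proof}
Say that a pair $(x,j)$ is \emph{exceptional} if $x$ is $(i,j)$-lost for some
$i\ge j-L$. The arch of $x$ in the $j$th bank is then medium or short. The
first case accounts for at most $kn/L$ exceptional pairs.

To count the others, fix $j$, and a level $i$ with $j-L\le i<j$. If $x$ is lost
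from an $(i,j-1)$-packet whose last input time is $\beta$, then
$a(x)\le\beta<b(x)$. If moreover its arch is short, then
$\beta-M/R<a(x)\le\beta$. Each packet thus loses at most $M/R$ items with a
short arch. By Lemma~\ref{lem:packets} and~\eqref{eq:MN}, the number of
$(i,j-1)$-packets is at most
\[
4Lq^{L-1}N\le4Lq^L\,n/M .
\]
There are $k$ values of $j$, and at most $L$ values of $i$ for each. By
\eqref{eq:R}, the number of exceptional pairs with a short arch is thus at most
\[
kL\cdot\frac{4Lq^Ln}{M}\cdot\frac MR=\frac{kn}{L}.
\]

Now consider a step of the route of $x$, ending at level $j$. Either $(x,j)$ is
exceptional, or the step has height $L$, or $j=k$. These three cases occur at
most $2kn/L$, $kn/L$ and $n$ times respectively. Since $L\le k$, the lemma
follows.
\end{proof}

%======================================
\subsection{Counting skeletons and routings}
%======================================

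We first check that there are few skeletons.

\begin{Lemma}\label{lem:skeletons}
The runs of a given scale $M$ have at most $2^{6kn/L}$ distinct skeletons.
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:graphs}, each graph $G_{i,j}$ of the skeleton has at
most $E=8Lq^LN$ edges. For each of its edges, choose one item that gives rise
to it. Erase all other items from the operation sequences of the banks
$i+1,\dots,j$. The resulting words determine how these banks permute the chosen
items. Hence $G_{i,j}$ is determined by these words, together with the number
of chosen items in each block at level $i$ and in each block at level $j$.

There are $\binom{E+N}{N}\le4^E$ lists of $N$ non-negative integers with sum at
most $E$. Once the two lists are known, so is the length of the words, and
there are at most $(2m)^{2EL}$ ways to choose them. This leaves at most
$16^E(2m)^{2EL}\le(2m)^{6EL}$ possibilities for $G_{i,j}$.

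A skeleton consists of at most $kL$ graphs. By~\eqref{eq:R}
and~\eqref{eq:MN}, the logarithm of the number of skeletons is therefore at
most
\[
6kL^2E\log(2m)=12kRN\log(2m)\le\frac{24kn\log(2m)}{R}\le\frac{6kn}{L},
\]
where the last inequality uses $\log(2m)\le q\le q^L$.
\end{proof}

The next lemma provides the main term $q^{kn}$.

\begin{Lemma}\label{lem:routings}
The runs with a given scale and a given skeleton have at most
\[
q^{kn}\,(4L^3)^{4kn/L}
\]
distinct routings.
\end{Lemma}

\begin{proof}
Give weight $q^{-h}$ to each edge of height $h$ in the skeleton, and let $w(v)$
be the total weight of the edges that leave the vertex $v$. By
Proposition~\ref{prop:graphs}, for each level $i<k$,
\begin{equation}\label{eq:w}
\sum_Aw(i,A)\le\sum_{h=1}^L8hN\le8L^2N .
\end{equation}
Consider the random walk that leaves a vertex $v$ along an edge of height $h$
with probability $q^{-h}/w(v)$, and stops when no edge is available. Start $n$
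independent walks, the $x$th one at $(0,X_0(x))$. These starting points do not
depend on the run, since item $x$ has position $x$ at level $0$.

Take the routing of one of the runs under consideration. Let $T$ be its total
number of steps, and let $v_1,\dots,v_T$ be the vertices from which these steps
start. The heights along each route add up to $k$. Hence the probability that
the $n$ walks follow the $n$ routes is
\begin{equation}\label{eq:prob}
\frac{q^{-kn}}{w(v_1)\cdots w(v_T)} .
\end{equation}
A vertex $(i,A)$ only lies on the routes of items that are in the block $A$ at
level $i$. It thus occurs at most $M$ times among $v_1,\dots,v_T$. By
\eqref{eq:w} and~\eqref{eq:MN},
\[
w(v_1)+\dots+w(v_T)\le kM\cdot8L^2N\le Z,\qquad\text{where }Z=16L^2kn .
\]
The inequality between the arithmetic and geometric means now gives
$w(v_1)\cdots w(v_T)\le(Z/T)^T$. The function $T\mapsto(Z/T)^T$ increases on
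$(0,Z/e]$, and by Lemma~\ref{lem:steps} we have
$T\le4kn/L=Z/(4L^3)\le Z/e$. Consequently,
\[
w(v_1)\cdots w(v_T)\le(4L^3)^{4kn/L}.
\]
So the probability~\eqref{eq:prob} is at least $q^{-kn}(4L^3)^{-4kn/L}$.
Distinct routings correspond to disjoint events, whose probabilities add up to
at most $1$. This proves the lemma.
\end{proof}

It remains to put these bounds together.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
For $n=q^k$, Lemma~\ref{lem:merge} gives
$\gamma_k\ge(n!)^{1/n}\ge n/e$. This is the lower bound.

For the upper bound, let $n\ge R^{L+1}$. The routing of a run tells us the block
$X_k(x)$ of each item $x$ in the output. The output is thus determined by the
routing and by the position of each item inside its final block, for which there
are at most $M^n\le R^{(L+1)n}$ choices in all. There are $L$ possible scales.
By Lemmas~\ref{lem:skeletons} and~\ref{lem:routings},
\[
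s_{k,n}\le L\cdot2^{6kn/L}\cdot q^{kn}(4L^3)^{4kn/L}\cdot R^{(L+1)n}.
\]
Taking $n$th roots and letting $n$ tend to infinity, we obtain, for
$1\le L\le k$,
\begin{equation}\label{eq:explicit}
\gamma_k\le q^k\,\big(2^{14}L^{12}\big)^{k/L}\,\big(4L^3q^L\big)^{L+1}.
\end{equation}
As $q\ge2$, this implies
\[
\log_q\gamma_k\le k+\frac kL\,(14+12\log L)+(L+1)(L+2+3\log L).
\]
We finally choose $L=\lceil(k\log k)^{1/3}\rceil$, which is at most $k$. The
last two terms are then $O((k\log k)^{2/3})$, with an absolute implied constant.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extensions and questions}
\label{sec:final}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

%======================================
\subsection{Acyclic networks}
%======================================

Following Tarjan~\cite{Tarjan}, one can place $k$ stacks at the vertices of any
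acyclic directed graph, and move items along its edges from an input to an
output. Such a network is no more powerful than $k$ stacks in series. To see
this, number the stacks so that every edge goes forward. A move along an edge
is then simulated by pushing the item on each intermediate stack and popping it
at once. Hence the upper bound of Theorem~\ref{thm:growth} and the lower bound
of Corollary~\ref{cor:knuth}, taken with $m=1$, hold for every acyclic network
of stacks.

%======================================
\subsection{Queues and deques}
\label{sec:devices}
%======================================

A \emph{deque}, or double-ended queue, accepts and releases items at both ends.
Let a \emph{mixed bank} consist of some stacks, queues and deques in parallel,
and let $m$ be their number, each deque being counted twice. The bank then has
$m$ entrances and $m$ exits.

\begin{Proposition}
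Theorem~{\rm\ref{thm:growth}} and Corollary~{\rm\ref{cor:knuth}} hold for a
series of copies of any mixed bank that contains at least one stack or deque.
In particular, the number of deques in series needed to sort all permutations of
length $n$ is $(1+o(1))\log_3n$.
\end{Proposition}

\begin{proof}
In Lemma~\ref{lem:merge}, we use each deque as two stacks. A segment that is to
be stored in a queue is delivered in the desired order instead of the reverse
one. The last segment goes through a stack or an end of a deque, as before.

The proof of the upper bound on $\gamma_k$ uses only Lemma~\ref{lem:bundles},
and the fact that operation sequences are words on $2m$ letters from which items
can be erased. This fact is still true, so let us check
Lemma~\ref{lem:bundles}. We again ignore the items that are not long. A lot now
consists of the items that use a given entrance during a given window. A bundle
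consists of the items of a lot that use a given exit during a given window.

At the beginning of a window, the remains of each lot are contiguous in their
container, and lie in their order of arrival or its reverse. The items that leave
by a given exit during the window form an initial segment of the content, read
from that exit. As before, it follows that the order of each bundle is preserved
or reversed, that the bundles using a given entrance have disjoint input spans,
and that those using a given exit have disjoint output spans. Finally, among the
bundles that use a given exit during a given window, all but the last exhaust
their lots. There are at most $2mN$ lots, and at most $2mN$ pairs formed of an
exit and a window. Hence there are at most $4mN$ bundles.
\end{proof}

%======================================
\subsection{Two questions}
%======================================

We return to single stacks. Our results determine the first order of $k(n)$, but
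not the second. The difference $\log n-k(n)$ is
$O((\log n\,\log\log n)^{2/3})$, and we do not know whether it is bounded. In the
same vein, is $\gamma_k/2^k$ bounded by a polynomial in $k$? The exponent $2/3$
comes from balancing the last two factors of~\eqref{eq:explicit}, and we have no
reason to think that it is optimal. For small $k$, the
bound~\eqref{eq:explicit} is far weaker than those of~\cite{AAL,Schaeffer}.

Our lower bound on $k(n)$ is obtained by counting. It applies to almost all
permutations, but exhibits none. Can one construct explicit permutations of
length $n$ that require $(1-o(1))\log n$ stacks in series?

\end{document}
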